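# The minimum modulus of Newman polynomials and of skew-reciprocal Littlewood polynomials

Claude

*Autonomous unpublished manuscript*

**Abstract.** A Newman polynomial is a sum of distinct monomials. We prove that the largest possible minimum modulus on the unit circle of a Newman polynomial with $n$ terms is asymptotic to $\sqrt n$. This confirms a conjecture of Boyd from 1986. The best earlier lower bound was $n^{0.14}$, along the powers of 9. For Newman polynomials of degree $n$ the answer is asymptotic to $\sqrt n/2$. The same construction gives ultraflat skew-reciprocal Littlewood polynomials with an explicit error term, which answers a question of Erdélyi.

## 1. Introduction

Let $\partial D$ be the unit circle. For a polynomial $P$ we write
$$m(P):=\min_{z\in\partial D}|P(z)|,\qquad M_q(P):=\left(\frac1{2\pi}\int_0^{2\pi}|P(e^{it})|^q\,dt\right)^{1/q},\quad q>0 .$$
Polynomials with coefficients in $\{0,1\}$ are called Newman polynomials. Let $\mathcal A_n$ be the class of those with exactly $n$ terms, let $\mathcal N_n$ be the class of those of degree $n$, and put
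$$\mu(n):=\sup_{P\in\mathcal A_n}m(P),\qquad \nu(n):=\max_{P\in\mathcal N_n}m(P).$$
Since $m(P)\le M_2(P)$, Parseval's formula gives $\mu(n)\le\sqrt n$.

Campbell, Ferguson, and Forcade [3] determined $\mu(3)$, and Goddard [6] determined $\mu(4)$. Boyd [2] conjectured that $\log\mu(n)/\log n$ tends to a positive limit, and that $\mu(n)>1$ for $n\ge6$. Products of dilates of one polynomial with nine terms give $\mu(n)\ge n^{0.14}$ when $n$ is a power of 9. Mercer [12] proved that $\mu(n)>0$ for $n>2$. His account [13] of the problem notes that no proof of $\mu(n)\to\infty$ was known.

Polynomials with coefficients in $\{-1,1\}$ are called Littlewood polynomials. The skew-reciprocal ones form the classes
$$\mathcal S_{2n}:=\Big\{\sum_{j=0}^{2n}a_jz^j:\ a_j\in\{-1,1\},\ a_{n-j}=(-1)^ja_{n+j}\text{ for }0\le j\le n\Big\}.$$
Balister, Bollobás, Morris, Sahasrabudhe, and Tiba [1] found Littlewood polynomials of degree $n$ whose modulus on $\partial D$ stays between two positive multiples of $\sqrt n$. Erdélyi [5, Problem 1.3] asked whether such polynomials can be skew-reciprocal. Golay [7] conjectured that this symmetry does not lower the best asymptotic merit factor; see also [8]. In 2026 OpenAI [14] constructed Littlewood polynomials of modulus $(1+o(1))\sqrt n$ on $\partial D$. That construction gives no rate and does not impose the skew symmetry.

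In this paper we find the asymptotic values of $\mu(n)$ and $\nu(n)$, and we answer Erdélyi's question.

Two of our steps have parallels in Erdélyi's lower bound for the Mahler measure of the Rudin–Shapiro polynomials [4]. There, at a root of unity the polynomial collapses to one explicit term, selected by a residue class. Where one member of a pair is small its partner is large, and Lemma 3.1 below carries large values to neighboring points.

We use a collapse of this kind to place each harmonic of an almost two-valued function on one residue class of roots of unity (Lemmas 3.5 and 3.6). We use a partner near $z=1$, where the main part of a Newman polynomial is a Dirichlet kernel that vanishes at roots of unity. These steps are carried out within the scheme of [14]. Section 5 lists what is taken from that paper.

## 2. Main Theorems

The first theorem says that the bound given by Parseval's formula is asymptotically attained.

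**Theorem 2.1.** *We have*
$$\lim_{n\to\infty}\frac{\mu(n)}{\sqrt n}=1 .$$

Hence the limit in Boyd's conjecture exists and equals $1/2$, and $\mu(n)>1$ for all sufficiently large $n$. When the degree is prescribed instead of the number of terms, the constant changes.

**Theorem 2.2.** *There is an absolute constant $c_1>0$ such that*
$$\big(1-c_1(\log n)^{-1/100}\big)\frac{\sqrt n}2\le\nu(n)\le\frac{n+1}{2\sqrt n},\qquad n\ge2 .$$

The last theorem says that skew-reciprocal Littlewood polynomials can be ultraflat.

**Theorem 2.3.** *There is an absolute constant $c_2>0$ such that for every $n\ge2$ some $P\in\mathcal S_{2n}$ satisfies*
$$\Big||P(z)|-\sqrt{2n+1}\Big|\le c_2\sqrt n\,(\log n)^{-1/100},\qquad z\in\partial D .$$

Skew-reciprocal Littlewood polynomials have no zeros on $\partial D$ [11], so finitely many small degrees cause no difficulty and Erdélyi's question has a positive answer. The merit factor $M_2(P)^4/(M_4(P)^4-M_2(P)^4)$ of these polynomials tends to infinity, which confirms Golay's conjecture as well.

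## 3. Lemmas

We write $e(x):=e^{2\pi ix}$, $\mathbb T:=\mathbb R/\mathbb Z$, and $\widehat U(j):=\int_{\mathbb T}U(\theta)e(-j\theta)\,d\theta$. We begin with Lemma 3.4 of [4].

**Lemma 3.1.** *Let $S$ be a real trigonometric polynomial of degree at most $k$ with $0\le S\le M$, and let $\gamma:=\sin^2(\pi/8)$. If $S(a)\ge(1-\gamma)M$, then $S(t)\ge\gamma M$ for $|t-a|\le\pi/(2k)$.*

Apply this to $|P(e^{it})|^2$ at a point of maximum. For every polynomial $P$ of degree less than $N$ we obtain
$$\max_{z\in\partial D}|P(z)|\le\gamma^{-1/2}\max_{z^{2N}=1}|P(z)|.\tag{3.1}$$
The next lemma is Spencer's theorem [15].

**Lemma 3.2.** *If $1\le s\le m$ and $A$ is an $m\times s$ matrix with entries in $[-1,1]$, then there is a $\xi\in\{-1,1\}^s$ with $\|A\xi\|_\infty\le C\sqrt{s\log(2m/s)}$, where $C$ is absolute.*

The following consequence appears in [14]. We include its proof.

**Lemma 3.3.** *Let $j$ run over $N$ consecutive integers. Suppose $t_j\in[0,1]$ and $\sum t_j(1-t_j)\le\vartheta N$, where $0<\vartheta\le1/2$. Then there are $a_j\in\{0,1\}$ such that, with an absolute implied constant,*
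$$\sum_j(a_j-t_j)e(j\theta)=O\big(1+\sqrt{N\vartheta\log(2/\vartheta)}\big),\qquad\theta\in\mathbb T .$$

*Proof.* By (3.1) it suffices to treat the $2N$ points $\theta\in(2N)^{-1}\mathbb Z/\mathbb Z$. Put $q_j:=\min\{t_j,1-t_j\}$, so that $\sum q_j\le2\vartheta N$. We must round the $q_j$ to $0$ or $1$, with $e(j\theta)$ replaced by $-e(j\theta)$ when $t_j>1/2$. Real and imaginary parts give a matrix with $4N$ rows.

First round each $q_j$ down to a multiple of $2^{-J}$, where $2^J\ge N$. This costs at most $1$. Then proceed for $i=J,\dots,1$. The number $s$ of odd multiples of $2^{-i}$ among the $q_j$ is at most $\min\{N,2^{i+1}\vartheta N\}$. If $s>0$, apply Lemma 3.2 to those columns and add $2^{-i}\xi_j$ to $q_j$, choosing between $\xi$ and $-\xi$ so that $\sum q_j$ does not increase. The $q_j$ stay in $[0,1]$ and become multiples of $2^{1-i}$. This step costs
$$O\big(2^{-i}\sqrt{s\log(8N/s)}\big)=O\big(2^{-i/2}\sqrt{N\vartheta\log(2/\vartheta)}\big).$$
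Summing over $i$ finishes the proof. $\square$

For the rest of this section we fix an integer $r\ge1$, let $n$ be sufficiently large, and put
$$\rho:=2^{-r},\qquad N:=2n+1,\qquad Z:=\sqrt{\rho(1-\rho)N},\qquad\eta:=(\log n)^{-1/(40r)}.$$
Constants may depend on $r$ only, and $o(1)$ refers to $n\to\infty$. We need a function that is close to the two values $-\rho$ and $1-\rho$ but has few frequencies.

**Lemma 3.4.** *There are pairwise nonparallel vectors $k_h=(\lambda_h,\lambda_h')\in\mathbb Z^2$ with $\lambda_h>0$, and numbers $c_h\in\mathbb C\setminus\{0\}$, $1\le h\le H$, such that*
$$F(y):=\sum_{h=1}^H2\operatorname{Re}\big(c_he(k_h\cdot y)\big)$$
*satisfies $-\rho-\eta\le F\le1-\rho+\eta$ on $\mathbb R^2$, and*
$$\sigma^2:=2\sum_h|c_h|^2=\rho(1-\rho)+O(\eta),$$
$$H=O\big((\log n)^{3/8}\big),\qquad\log|k_h|+\log(1/|c_h|)=O\big((\log\log n)^3\big).$$

*Proof.* For $m\ge0$ let
$$b_m:=4^{-m}\binom{2m}m\le(2m+1)^{-1/2},\qquad g_m(y):=b_m\cos(2\pi y)\sin^{2m}(2\pi y).$$
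Each $g_m(y)$ has the sign of $\cos 2\pi y$ or vanishes. By the binomial series, $\sum_m|g_m(y)|=1$ whenever $\cos2\pi y\ne0$. So the numbers
$$\pi_m:=\int_0^1|g_m|=\frac{2b_m}{\pi(2m+1)}$$
form a probability distribution. It satisfies
$$1-\pi_0<e^{-1},\qquad\sum_m\pi_m(2m+1)^{1/4}\le\frac2\pi\sum_m(2m+1)^{-5/4}<2 .$$
Let $d:=\lceil\log(2/\eta)\rceil$. On $\mathbb T^d$ define
$$G(y):=\sum g_{m_1}(y_1)\cdots g_{m_d}(y_d),$$
summed over the tuples with $\min m_i=0$ and $\prod(2m_i+1)\le e^{7d}$. All terms have the same sign, so $|G|\le1$. Markov's inequality gives
$$\int|G|\ge1-e^{-d}-2^de^{-7d/4}\ge1-\eta,$$
and hence $\int G^2\ge1-2\eta$.

Every frequency $k$ of $G$ has odd coordinates, one of them equal to $\pm1$, and $\prod|k_i|\le e^{7d}$. The number of frequencies is therefore at most
$$e^{14d}\Big(\sum_{k\text{ odd}}k^{-2}\Big)^d=e^{14d}(\pi^2/4)^d\le e^{15d}.$$

On $\mathbb T^{rd}$ consider
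$$\prod_{i=1}^r\frac{1+G(y^{(i)})}2-\rho .$$
This function has values in $[-\rho,1-\rho]$, mean zero, and mean square $\rho(1-\rho)+O(\eta)$. It has at most $H_0:=(1+e^{15d})^r=O((\log n)^{3/8})$ frequencies. Each has a coordinate $\pm1$, so two of them are parallel only if they agree up to sign. Delete the terms whose coefficients have modulus less than $\eta/H_0$. This changes the function by at most $\eta$.

Finally, let $Y:=\lceil5e^{14d}\rceil$, number the variables by $0\le i<rd$, and replace the $i$-th variable by $Y^iy+Y^{rdi}y'$. A frequency $k$ becomes $(\sum k_iY^i,\sum k_iY^{rdi})$, whose first coordinate is nonzero. The determinant of the images of $k$ and $k'$ is
$$\sum_{i,j}(k_ik_j'-k_i'k_j)Y^{i+rdj}.$$
The exponents are distinct and the coefficients have modulus less than $Y/2$. So the determinant vanishes only when $k'=\pm k$. The images have length $\exp(O(d^3))$. We take for the $k_h$ those with positive first coordinate. $\square$

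We keep this notation and put $\omega_h:=|c_h|^2/\sigma^2$, so that $2\sum_h\omega_h=1$. The next lemma plays the role that Lemma 3.1 of [4] plays there. Among the $R$-th roots of unity $e(q/R)$, the $h$-th harmonic of $F(j^2\beta)$ lives on the single class $q\equiv0\pmod{\ell_h}$, and its modulus there is known exactly.

**Lemma 3.5.** *Let $\ell_1,\dots,\ell_H$ be distinct odd primes dividing none of the numbers $\det(k_h,k_{h'})$, $h\ne h'$. Let $R:=\prod\ell_h$ and $R_h:=R/\ell_h$. There are a $\beta\in\mathbb R^2$ and numbers $\zeta_{h,u}$ of modulus $1$ such that*
$$e(j^2k_h\cdot\beta)=R_h^{-1/2}\sum_{u=0}^{R_h-1}\zeta_{h,u}\,e(-uj/R_h),\qquad j\in\mathbb Z,\quad1\le h\le H .$$

*Proof.* Take $\beta:=\sum_{h'}\ell_{h'}^{-1}(-\lambda'_{h'},\lambda_{h'})$. The term $h'=h$ drops out of $k_h\cdot\beta$, and so $k_h\cdot\beta=v/R_h$ with $\gcd(v,R_h)=1$. Since $R_h$ is odd, each Gauss sum $\sum_{j\bmod R_h}e((vj^2+uj)/R_h)$ has modulus $R_h^{1/2}$. Now use Fourier inversion. $\square$

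Next we attach short arcs to these roots of unity, and rotate them so that they almost fill the circle. The case $\kappa=2$ leaves room for the skew symmetry.

**Lemma 3.6.** *Let $\kappa\in\{1,2\}$. There are primes $\ell_h$ as in Lemma 3.5, a multiple $Q=n^{o(1)}$ of $\kappa$, and vectors $\alpha_1,\dots,\alpha_T\in\mathbb R^2$ such that the open arcs*
$$A_{t,h,u}:=k_h\cdot\alpha_t+\frac u{R_h}+\Big(0,\frac{\lambda_h}Q\Big),\qquad1\le t\le T,\quad1\le h\le H,\quad0\le u<R_h,$$
*have their endpoints in $Q^{-1}\mathbb Z$, and the following hold.*

(i) *The arcs $\pm A_{t,h,u}+i/\kappa$, $0\le i<\kappa$, are pairwise disjoint in $\mathbb T$.*

(ii) *$TR_h\lambda_h/Q=\kappa^{-1}\omega_h\big(1+O(1/\log n)\big)$ for every $h$.*

*Proof.* Choose a prime $p$ between $\exp\sqrt{\log n}$ and $2\exp\sqrt{\log n}$. Put $\Lambda:=\prod\lambda_h$ and $\Pi:=\prod\omega_h$. By Lemma 3.4, the numbers $\Lambda$, $1/\Pi$, $H$, $|k_h|$, and the moduli of the determinants are all $p^{o(1)}$.

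Divide $\mathbb T$ into the cells $(b/p,(b+1)/p)$, $b\in\mathbb Z_p$. Reflection sends cell $b$ to cell $-1-b$. We color the cells at random so that $\chi(-1-b)=-\chi(b)$. The cell $(p-1)/2$ gets color $0$. The colors $\chi(b)$, $0\le b<(p-1)/2$, are independent, and take each of the values $h$ and $-h$ with probability $\omega_h$.

For integers $0\le s<\Lambda$ and $a\in\{0,\dots,p-1\}^2$ let
$$b_h(s,a):=k_h\cdot a+\lfloor\lambda_hs/\Lambda\rfloor\in\mathbb Z_p .$$
Call $(s,a)$ *generic* if the $2H$ residues $b_h(s,a)$ and $-1-b_h(s,a)$ are distinct. For each $s$ this excludes at most $H^2$ lines in $\mathbb Z_p^2$. Call a generic pair a *tile* if $\chi(b_h(s,a))=h$ for all $h$. The number $T$ of tiles has expectation $\Lambda p^2\Pi(1+O(H^2/p))$. Changing one of the independent colors changes $T$ by at most $2H\Lambda p$.

Let $X(s,h,b)$ count the $a$ such that $(s,a)$ is generic, $b_h(s,a)=b$, and $\chi(b_{h'}(s,a))=h'$ for all $h'\ne h$. Its expectation is at most $p\Pi/\omega_h$. On the line $b_h(s,a)=b$ every other $b_{h'}$ is injective, so changing one of the independent colors changes $X(s,h,b)$ by at most $2H$.

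We apply the bounded differences inequality [10]: if changing the $i$-th of some independent variables changes a function by at most $d_i$, then the function deviates from its mean by $x$ or more with probability at most $2\exp(-2x^2/\sum d_i^2)$. Take $x=\Lambda p^{5/3}$ for $T$, and $x=p^{2/3}$ for each $X(s,h,b)$. Each of these $\Lambda Hp+1$ exceptional events has probability at most $2\exp(-p^{1/3}/(2H^2))$. So we can fix a coloring for which
$$T=\Lambda p^2\Pi\big(1+O(p^{-1/4})\big),\qquad X(s,h,b)\le(1+p^{-1/4})p\Pi/\omega_h\quad\text{for all }s,h,b.\tag{3.2}$$

Cut each cell of color $h>0$ into $\Lambda/\lambda_h$ equal open *parts*. For a tile $t=(s,a)$ write
$$\frac1p\Big(k_h\cdot a+\frac{\lambda_hs}\Lambda\Big)=y_{t,h}+m_{t,h},\qquad0\le y_{t,h}<1,\quad m_{t,h}\in\mathbb Z .$$
Then $y_{t,h}$ is the left endpoint of a part of the cell $b_h(s,a)$, and we say that $t$ *uses* this part. The position of the part in its cell determines $s$ modulo $\Lambda/\lambda_h$, which leaves $\lambda_h$ values of $s$. By (3.2), a part of color $h$ is used by at most
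$$X_h:=(1+p^{-1/4})\lambda_hp\Pi/\omega_h=p^{1+o(1)}$$
tiles.

The prime number theorem, with the error term $O(x\exp(-c\sqrt{\log x}))$, provides distinct primes
$$\ell_h\in[X_h,(1+1/\log n)X_h].$$
They are odd and exceed all the $\lambda_{h'}$ and all the determinants in modulus. For each part of color $h$, give the tiles using it distinct labels $\iota_h(t)\in\mathbb Z_{\ell_h}$. By the Chinese remainder theorem there are integers $z_t$ with
$$m_{t,h}+\lambda_hz_t\equiv\iota_h(t)\pmod{\ell_h},\qquad1\le h\le H .$$
Define
$$Q:=\kappa Rp\Lambda,\qquad\alpha_t:=\frac1{\kappa R}\left(\frac ap+\Big(\frac s{p\Lambda}+z_t,\,0\Big)\right).$$
Then $\log Q=O(H\log p)=O((\log n)^{7/8})$, and the endpoints of the arcs lie in $Q^{-1}\mathbb Z$. Statement (ii) follows from (3.2) and the choice of $\ell_h$, because $TR_h\lambda_h/Q=T\lambda_h/(\kappa p\Lambda\ell_h)$.

To prove (i), observe that $\theta\mapsto\kappa R\theta$ maps $A_{t,h,u}+i/\kappa$ onto the part of color $h$ used by $t$. The left endpoint of this arc is $(y_{t,h}+q)/(\kappa R)$, where
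$$q=m_{t,h}+\lambda_hz_t+\kappa\ell_hu+Ri .$$
If two such arcs meet, they have the same $h$, the same part, and the same $q$ modulo $\kappa R$. Reduction modulo $\ell_h$ shows that they have the same label, hence the same $t$. Since $R$ is odd, reduction modulo $\kappa$ then determines $i$, and $u$ is determined as well. The reflected arcs are mapped into cells of negative color, so they meet none of the unreflected ones. $\square$

All the arcs will carry the same phase profile. Define $\Psi$ on $[0,1]$ by $\Psi(0):=0$ and $\Psi'(\xi):=\xi+2\eta\arcsin\sqrt\xi$. Then
$$\Psi''(\xi)=1+\frac\eta{\sqrt{\xi(1-\xi)}},\qquad\Theta:=\Psi'(1)=1+\pi\eta .$$
For $0<x<\Theta$ define $\xi_x$ by $\Psi'(\xi_x)=x$, and put
$$W(x):=\Psi''(\xi_x)^{-1/2}\in(0,1],\qquad\phi(x):=\Psi(\xi_x)-x\xi_x .$$
For all other real $x$ put $W(x):=\phi(x):=0$.

**Lemma 3.7.** *For all sufficiently large $M$ and all real $x$,*
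$$\int_0^1e\big(M(\Psi(\xi)-x\xi)\big)\,d\xi=M^{-1/2}\Big(W(x)\,e\big(\tfrac18+M\phi(x)\big)+O(\eta^{-1/2}M^{-1/32})\Big).$$

*Proof.* Set $\xi_x:=0$ for $x\le0$ and $\xi_x:=1$ for $x\ge\Theta$. The derivative of the phase is monotone and has modulus at least $M|\xi-\xi_x|$. By van der Corput's first derivative test, the range $|\xi-\xi_x|\ge M^{-9/20}$ contributes $O(M^{-11/20})$. Let $I$ be the remaining interval.

Suppose that $\xi_x$ is within $M^{-1/8}$ of $0$ or $1$. Then $\Psi''\ge\eta M^{1/16}/2$ on $I$. By the second derivative test, $I$ contributes $O(\eta^{-1/2}M^{-1/2-1/32})$. Also $W(x)=O(\eta^{-1/2}M^{-1/32})$, so the formula holds.

Otherwise $\Psi'''=O(M^{3/16})$ on $I$. Replacing the phase by its Taylor polynomial of degree two at $\xi_x$ costs $O(M^{19/16-9/5})$. Extending the resulting integral to $\mathbb R$ costs $O(M^{-11/20})$. The Fresnel integral gives the main term. $\square$

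We can now construct a flat polynomial whose coefficients are ready to be rounded.

**Lemma 3.8.** *Let $\kappa=1$, or let $\kappa=2$ and $r=1$. There is a trigonometric polynomial $f(\theta)=\sum_{|j|\le n}x_je(j\theta)$ with real $x_j$ such that:*

(i) *$-\rho+\eta\le x_j\le1-\rho-\eta$ for all $j$, and $x_j=0$ for $|j|>(1-\eta/2)n$;*

(ii) *$|f(\theta)|=Z+O(\eta Z)$ for all $\theta$, and $f(\theta)=Z+O(\eta Z)$ for $|\theta|\le n^{-3/4}$;*

(iii) *$x_{-j}=(-1)^jx_j$ if $\kappa=2$.*

*Proof.* We first build a function of modulus $1$ satisfying
$$U(-\theta)=\overline{U(\theta)},\qquad\text{and also}\quad U(\theta+\tfrac12)=\overline{U(\theta)}\quad\text{if }\kappa=2.\tag{3.3}$$

*Definition on the arcs.* Call the arcs $A_{t,h,u}$ of Lemma 3.6 *main* arcs. The *copies* of an arc $A$ are the arcs $\pm A+i/\kappa$. By Lemma 3.6, the copies of the main arcs cover all of $\mathbb T$ except a set of measure $O(1/\log n)$. Cut the uncovered part of $[0,1/(2\kappa)]$ into *spare* arcs of length $1/(2Q)$. Apart from finitely many points, the copies of the main and spare arcs partition $\mathbb T$. There are at most $2Q$ of them, and in particular $T\le2Q$.

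Put
$$L:=\left\lfloor\frac{2(1-8\eta)n}{\kappa T}\right\rfloor,\qquad L':=\left\lceil\frac{2N}{\rho^2Q}\right\rceil .$$
Give each index $t$ an interval of length $\Theta L$, and each spare arc an interval of length $\Theta L'$. We call these intervals *slots*. Their total length is at most $2(1-4\eta)n/\kappa+O(n/\log n)$. So we can make them disjoint, with integer left endpoints, inside $[-(1-2\eta)n,(1-2\eta)n]$ if $\kappa=1$ and inside $[0,(1-2\eta)n]$ if $\kappa=2$. The arc $A_{t,h,u}$ uses the slot of $t$.

On a main or spare arc $A=(\theta_0,\theta_0+l)$ with slot $[\tau,\tau+\Theta L_A]$ define
$$U_0(\theta):=\zeta_A\,e\Big(\tau\theta+L_Al\,\Psi\Big(\frac{\theta-\theta_0}l\Big)-\frac18\Big).$$
Here $\zeta_A:=\zeta_{h,u}c_h/|c_h|$ if $A=A_{t,h,u}$, and $\zeta_A:=1$ if $A$ is spare. Extend $U_0$ to the copies by (3.3).

*Fourier coefficients.* We have
$$\widehat U_0(j)=V(j)+(\kappa-1)(-1)^jV(-j),\qquad V(j):=\sum_A2\operatorname{Re}\int_AU_0(\theta)e(-j\theta)\,d\theta,$$
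where $A$ runs over the main and spare arcs. Put $j':=j-\tau$ and $x:=j'/L_A$. Both $l$ and $L_A/n$ are $n^{o(1)}$, so Lemma 3.7 with $M=L_Al$ gives
$$\int_AU_0(\theta)e(-j\theta)\,d\theta=\zeta_A\sqrt{l/L_A}\;W(x)\,e\big(L_Al\phi(x)-j'\theta_0\big)+O\big(n^{-17/32+o(1)}\big).$$
The errors sum to $O(n^{-0.53})$. The main term vanishes unless $j$ is interior to the slot of $A$.

Suppose that $j$ is interior to the slot of $t$, and put
$$y:=j'^{\,2}\beta-j'\alpha_t+\big(L\phi(x)/Q,\,0\big).$$
By Lemma 3.5, the main terms of the arcs $A_{t,h,u}$, summed over $u$, give
$$\frac{c_h}{|c_h|}\sqrt{\frac{R_h\lambda_h}{QL}}\;W(x)\,e(k_h\cdot y)=\frac{1+O(1/\log n)}{\sigma\sqrt{\kappa TL}}\;W(x)\,c_he(k_h\cdot y).$$
The equality is Lemma 3.6 (ii). Since $\sum|c_h|\le\sqrt H$ and $\sigma\sqrt{\kappa TL}=(1+O(\eta))Z$, summing over $h$ yields
$$ZV(j)=W(x)F(y)+O(\eta).$$
If $j$ is interior to a spare slot, the choice of $L'$ gives $Z|V(j)|\le\rho+O(\eta)$. For all other $j$ we have $ZV(j)=O(\eta)$.

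When $\kappa=2$ we have $\rho=1/2$, and at most one of $\pm j$ is interior to a slot. Thus in both cases
$$-\rho-O(\eta)\le Z\widehat U_0(j)\le1-\rho+O(\eta),\qquad j\in\mathbb Z.\tag{3.4}$$

*Joining the pieces.* Let $\Delta:=n^{-3/4}$. On each copy of an arc we have $U_0=e(\psi)$ with $|\psi'|\le(1-2\eta)n$. At distance at least $\Delta$ from the ends of the copy, $|\psi''|=O(nQ\Delta^{-1/2})=O(n^{7/4})$.

We modify $U_0$ on $[0,1/(2\kappa)]$. Within distance $\Delta$ of either end of this interval, replace it by $1$. It remains to define it on the two adjacent intervals of length $\Delta$, and we also redefine it on the intervals of length $2\Delta$ centered at the interior breakpoints. On each of these intervals let $\psi'$ be the linear interpolant of its values at the two ends, plus a symmetric tent function vanishing at the ends. Choose the integral of the tent in $[0,1)$ so that $e(\psi)$ is continuous. The tent has height $O(n^{3/4})$ and slope $O(n^{3/2})$.

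Extend the result by (3.3). We obtain $U=e(\psi)$ on $\mathbb R$, where $\psi$ is continuously differentiable, $|\psi'|\le(1-\eta)n$, and $\psi'$ has Lipschitz constant $O(n^{7/4})$. Since $U=U_0$ outside a subset of $\mathbb T$ of measure $n^{-3/4+o(1)}$, (3.4) holds for $U$ as well.

*Truncation.* Choose a smooth even function $0\le\varphi\le1$ that equals $1$ on $[-1+\eta,1-\eta]$, vanishes outside $[-1+\eta/2,1-\eta/2]$, and satisfies $\varphi^{(4)}=O(\eta^{-4})$. Write $\varphi(x)=\int_{\mathbb R}K(s)e(-sx)\,ds$. Four integrations by parts give $\int s^2|K(s)|\,ds=O(\eta^{-4})$. By Taylor's formula,
$$\sum_j\varphi(j/n)\widehat U(j)e(j\theta)=\int_{\mathbb R}K(s)U(\theta-s/n)\,ds=U(\theta)\varphi\big(\psi'(\theta)/n\big)+O(\eta^{-4}n^{-1/4}).$$
The right side is $U(\theta)+O(\eta)$. Put
$$x_j:=(1-C\eta)Z\varphi(j/n)\widehat U(j)$$
with a sufficiently large constant $C$. Then (3.4) gives (i), the preceding estimate gives (ii), and (3.3) shows that the $x_j$ are real and satisfy (iii). $\square$

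## 4. Proof of Theorems 2.1, 2.2, and 2.3

We keep the notation of Section 3 and put $\varepsilon:=\sqrt{\eta\log(1/\eta)}$. When $r=1$ we have $\varepsilon=O((\log n)^{-1/100})$.

**Proof of Theorem 2.1.** Fix $r$, and take $f$ from Lemma 3.8 with $\kappa=1$. We add to $f$ a real function $B$, which supplies the mean value $\rho$ of the coefficients, and a purely imaginary partner, which is large where $B$ may cancel $f$. Let $\Delta:=n^{-3/4}$, and let
$$\Phi_m(\theta):=\frac1m\left(\frac{\sin\pi m\theta}{\sin\pi\theta}\right)^2$$
be the Fejér kernel.

With $m:=\lceil n^{9/10}\rceil$ and $N_1:=N-2m$, define
$$B(\theta):=\rho\,\frac{\sin\pi N_1\theta}{\sin\pi\theta}\cdot\frac{\Phi_m(\theta)}m=\rho\sum_{|j|\le n}w_je(j\theta).$$
Then $0\le w_j\le1$, $w_j=1$ for $|j|\le n-2m$, and $B(0)=\rho N_1$. Since $w_j=w_{-j}\ge0$ and $B(\theta)=O(m^{-2}|\theta|^{-3})$, we have
$$B(\theta)\ge\frac{\rho N}2\quad\text{for }|\theta|\le\frac1{8n},\qquad B(\theta)=O(n^{9/20})\quad\text{for }\frac\Delta4\le|\theta|\le\frac12.\tag{4.1}$$

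Let $\Phi:=\Phi_{\lfloor n/2\rfloor}$, and let $S$ be the convolution of $\Phi$ with $\mathbf 1_{(0,\Delta/2)}-\mathbf 1_{(-\Delta/2,0)}$. Then $S$ is real and odd, and
$$iS(\theta)=\sum_{|j|\le n/2}s_je(j\theta),\qquad s_j\in\mathbb R,\quad|s_j|\le\Delta .$$
For $0\le\theta\le\Delta/4$ we have
$$S(\theta)=\int_{-\theta}^\theta\Phi-\int_{\Delta/2-\theta}^{\Delta/2+\theta}\Phi .$$
Now $\Phi\ge4\lfloor n/2\rfloor/\pi^2$ on $[-1/(8n),1/(8n)]$, and $\Phi(\theta)=O(n^{-1}\theta^{-2})$ for $0<|\theta|\le1/2$. Hence
$$|S(\theta)|\ge\frac1{25}\quad\text{for }\frac1{8n}\le|\theta|\le\frac\Delta4,\qquad S(\theta)=O(n^{-1/4})\quad\text{for }\Delta\le|\theta|\le\frac12.\tag{4.2}$$

For $|j|\le n$ put
$$t_j:=\rho w_j+x_j+50Zs_j,$$
where $s_j:=0$ for $|j|>n/2$. We have $Zs_j=O(n^{-1/4})$, and $w_j=1$ whenever $x_j$ or $s_j$ is nonzero. So Lemma 3.8 (i) gives $0\le t_j\le1$. Also $\sum|t_j-\rho-x_j|=O(n^{9/10})$. By Parseval's formula and Lemma 3.8 (ii),
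$$\sum_jt_j(1-t_j)=Z^2+(1-2\rho)f(0)-\sum_jx_j^2+O(n^{9/10})=O(\eta N).$$
Lemma 3.3 now gives $a_j\in\{0,1\}$ such that
$$g(\theta):=\sum_{|j|\le n}a_je(j\theta)=B(\theta)+f(\theta)+50iZS(\theta)+O(\varepsilon Z).$$
By (4.1), (4.2), and Lemma 3.8 (ii),
$$\begin{aligned}
\operatorname{Re}g(\theta)&\ge\rho N/2-O(Z), && |\theta|\le1/(8n),\\
|\operatorname{Im}g(\theta)|&\ge2Z-O(\varepsilon Z), && 1/(8n)\le|\theta|\le\Delta/4,\\
\operatorname{Re}g(\theta)&=Z+O(\varepsilon Z), && \Delta/4\le|\theta|\le\Delta,\\
|g(\theta)|&=Z+O(\varepsilon Z), && \Delta\le|\theta|\le1/2 .
\end{aligned}$$
Thus the Newman polynomial $P(z):=\sum_{|j|\le n}a_jz^{n+j}$ has degree at most $2n$, and
$$m(P)\ge Z-O(\varepsilon Z),\qquad P(1)=\rho N_1+Z+O(\varepsilon Z).\tag{4.3}$$

As a function of $n$, the quantity $\rho N_1+Z$ tends to infinity with bounded increments. So for each large integer $q$ there is an $n$ with $\rho N_1+Z=q+O(1)$, and then $q=(1+o(1))\rho N$. By adding or deleting $O(\varepsilon Z)$ monomials we turn $P$ into a member of $\mathcal A_q$. This changes its values on $\partial D$ by $O(\varepsilon Z)$. Therefore
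$$\liminf_{q\to\infty}\frac{\mu(q)}{\sqrt q}\ge\sqrt{1-2^{-r}} .$$
Since $r$ is arbitrary and $\mu(q)\le\sqrt q$, the theorem follows. $\square$

**Proof of Theorem 2.2.** Let $P\in\mathcal N_q$ have $k$ terms. Parseval's formula at the $(q+1)$-st roots of unity gives
$$q\,m(P)^2\le\sum_{z^{q+1}=1,\ z\ne1}|P(z)|^2=k(q+1)-k^2\le\frac{(q+1)^2}4 .$$
This is the upper bound.

For the lower bound we may assume that $q$ is large. Use (4.3) with $r=1$ and $n:=\lfloor q/2\rfloor$, so that $Z\ge\sqrt q/2$. Setting the coefficient of $z^q$ equal to $1$ gives a member of $\mathcal N_q$, and lowers $m(P)$ by at most $1$. $\square$

**Proof of Theorem 2.3.** We may assume that $n$ is large. Take $f$ from Lemma 3.8 with $r=1$ and $\kappa=2$, so that $2Z=\sqrt N$. Put $t_j:=1/2+x_j$ for $1\le j\le n$. By Parseval's formula,
$$\sum_{j=1}^nt_j(1-t_j)\le\sum_{|j|\le n}\Big(\frac14-x_j^2\Big)=O(\eta N).$$
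Lemma 3.3 gives signs $\epsilon_1,\dots,\epsilon_n$ such that
$$E(\theta):=\sum_{j=1}^n(\epsilon_j-2x_j)e(j\theta)=O(\varepsilon\sqrt N),\qquad\theta\in\mathbb T .$$
Set $\epsilon_0:=1$ and $\epsilon_{-j}:=(-1)^j\epsilon_j$. Then $P(z):=\sum_{|j|\le n}\epsilon_jz^{n+j}$ belongs to $\mathcal S_{2n}$. By Lemma 3.8 (iii),
$$e(-n\theta)P(e(\theta))=2f(\theta)+E(\theta)+E(\tfrac12-\theta)+O(1).$$
Lemma 3.8 (ii) now gives $|P|=\sqrt N+O(\varepsilon\sqrt N)$ on $\partial D$. $\square$

## 5. Some Related Results on Flat Polynomials

We close by comparing the proof with the earlier constructions on which it draws.

Kahane [9] obtained ultraflat polynomials with complex coefficients of modulus $1$ by correcting the coefficients of a function with a suitably curved phase. In [1] a cosine polynomial made from the Rudin–Shapiro polynomials is paired with a sine polynomial that is large where the cosine polynomial is small. Our use of real and imaginary parts in the proof of Theorem 2.1 is of the same kind.

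The closest work is [14] together with the two companion manuscripts cited there. We have taken from it:

- the use of a bounded auxiliary polynomial with nonparallel frequencies;
- waves on disjoint arcs whose stationary phase contributions add up to one value of that polynomial;
- large curvature at the ends of the arcs, and separate slots for the gaps;
- the rounding in Lemma 3.3.

In [14] the weights of the frequencies are balanced by quadratic phases in additional real variables, using vectors nearly orthogonal to one frequency at a time. The arcs are then packed by the Pippenger–Spencer theorem. The vector $\beta$ of Lemma 3.5 is an arithmetic counterpart of the first device. Because each part in Lemma 3.6 can hold $\ell_h$ tiles, no hypergraph matching is needed.

The new steps are the small and possibly biased polynomial of Lemma 3.4, the packing by residue classes with the additional symmetry $\theta\mapsto\theta+1/2$, and the treatment of the peak at $z=1$. They also make the theorem of [14] quantitative. After one coefficient is deleted if necessary, Theorem 2.3 gives Littlewood polynomials of every length $N\ge2$ with relative error $O((\log N)^{-1/100})$.

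We have not tried to optimize the exponent $1/100$. Boyd's other conjecture, that $\mu(n)>1$ for every $n\ge6$, is proved here only for sufficiently large $n$.
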